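\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Rees valuations and the stable Harbourne conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal of big height $h\ge 2$ in a regular ring. It is known that $I^{(hn)}\subset I^n$ for all $n$. We show in Theorem \ref{Main} that the slope $h$ can always be lowered: there is a positive integer $k$ such that $I^{(m)}$ lies in the integral closure of $I^n$ whenever $m\ge (h-\frac1k)n$. It follows that the stable Harbourne conjecture is true, and that the resurgence of $I$ is strictly less than $h$. These results hold in every regular ring, including those of mixed characteristic.

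In the final section we show that for a radical ideal in a polynomial ring over a perfect field, $k$ can be taken to be the degree of the variety defined by $I$. This gives an explicit threshold for Harbourne's containment.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Symbolic powers and the containment problem}

Let $I$ be an ideal in a Noetherian ring $R$, and let $W$ be the complement of the union of the associated primes of $R/I$. The symbolic powers of $I$ are the ideals
$$
I^{(n)}=I^nR_W\cap R.
$$
The big height of $I$ is the largest height of an associated prime $P$ of $R/I$. It is an upper bound for the analytic spreads $\ell(IR_P)$.

The following theorem was proven by Ein, Lazarsfeld and Smith for smooth complex varieties, and by Hochster and Huneke for regular rings containing a field. In mixed characteristic it is due to Ma and Schwede for radical ideals in excellent rings, and to Murayama in general.

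\begin{Theorem}\label{Uniform}(\cite{ELS}, \cite{HH2}, \cite{MS}, \cite{Mu})
Let $I$ be an ideal in a regular ring $R$, and let $h$ be a positive integer such that $\ell(IR_P)\le h$ for all $P\in{\rm Ass}(R/I)$. Then $I^{(hn)}\subset I^n$ for all $n\ge1$.
\end{Theorem}

Harbourne conjectured that $hn$ can be replaced with $hn-h+1$ when $I$ is radical of big height $h$. This is false already for $h=n=2$ (\cite{DST}). Grifo proposed that it can only fail for finitely many $n$.

\begin{Conjecture}\label{Conj}(The stable Harbourne conjecture, \cite{G})
Let $I$ be a radical ideal of big height $h$ in a regular ring. Then $I^{(hn-h+1)}\subset I^n$ for all $n\gg0$.
\end{Conjecture}

The case $h=1$ is trivial. For $h\ge 2$, Grifo asked more generally if $h-1$ can be replaced with an arbitrary constant. A still stronger question concerns the resurgence
$$
\rho(I)=\sup\left\{\tfrac mn\mid I^{(m)}\not\subset I^n\right\}
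$$
of Bocci and Harbourne \cite{BoH}. Theorem \ref{Uniform} gives $\rho(I)\le h$. Grifo, Huneke and Mukundan \cite{GHM1} say that $I$ has expected resurgence if $\rho(I)<h$, and ask if this always holds.

The earlier results known to us treat special classes of ideals. Conjecture \ref{Conj} holds if $R/I$ is $F$-pure (\cite{GH}), and for sufficiently large general sets of points in projective space (\cite{BGHN}). Expected resurgence holds for squarefree monomial ideals (\cite{DD}), for certain ideals whose symbolic powers are saturated powers (\cite{GHM1}), and for ideals defining Gorenstein rings, under an additional hypothesis in characteristic zero (\cite{GHM2}).

\subsection{The containment theorem with a smaller slope}

We answer these questions for all ideals in all regular rings. We write $\overline J$ for the integral closure of an ideal $J$.

\begin{Theorem}\label{Main}
Let $I$ be an ideal in a regular ring $R$. Let $s\ge 1$ and $h\ge2$ be integers such that $\ell(IR_P)\le h$ for all $P\in{\rm Ass}(R/I)$. Then there exists a positive integer $k$ such that
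$$
I^{(m)}\subset\overline{(I^{(s)})^n}
$$
for all positive integers $m,n$ with $m\ge\left(h+s-1-\frac1k\right)n$.
\end{Theorem}

\begin{Theorem}\label{Stable}
With the assumptions of Theorem \ref{Main}, the following hold.
\begin{enumerate}
\item[1)] For every integer $C\ge0$ there exists $n_0$ such that
$$
I^{((h+s-1)n-C)}\subset (I^{(s)})^n\mbox{ for all }n\ge n_0.
$$
\item[2)] $\rho(I)<h$.
\end{enumerate}
In particular, Conjecture \ref{Conj} is true.
\end{Theorem}

Conjecture \ref{Conj} is the case $s=1$, $C=h-1$ of 1). Both theorems are proven in Section \ref{SecProof}. Theorem \ref{Uniform} is used only for the assertions about $\rho(I)$.

\subsection{An explicit bound in polynomial rings}

The integer $k$ must depend on $I$, since there are radical ideals of big height $h$ whose resurgence is arbitrarily close to $h$ (\cite{BoH}). In Section \ref{SecEff} we bound $k$ in a polynomial ring.

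\begin{Theorem}\label{Effective}
Let $K$ be a perfect field and $I$ be a radical ideal of big height $h\ge2$ in $K[x_1,\ldots,x_N]$. Let $\delta$ be the sum of the degrees of the irreducible components of the closure of $V(I)$ in $\PP^N$. Then Theorem \ref{Main} holds with $k=\delta$ for all $s$. Further,
$$
I^{(hn-h+1)}\subset I^n\mbox{ for all }n\ge\delta(hN-1),
$$
and
$$
\rho(I)\le h-\frac{1}{\delta(hN-h+1)}.
$$
\end{Theorem}

\subsection{Finite extensions and Rees valuations}

Theorem \ref{Main} can be checked on the finitely many Rees valuations of $I^{(s)}$. This approach to resurgence is due to DiPasquale, Francisco, Mermin and Schweig \cite{DFMS}. The passage from integral closures to expected resurgence is as in DiPasquale and Drabkin \cite{DD}. The problem is to prove a strict inequality at each of these valuations.

We explain how this is done when $R$ has characteristic $p>0$, $s=1$, and $I$ is radical of height at least two. Let $v$ be a Rees valuation of $I$, and $a=v(I)$. We construct a two dimensional regular local $R$-algebra $S$, with regular parameters $z,t$, such that $S/zS$ is the valuation ring of $v$ and $z^k\in IS$ for some $k$. For $q=p^e$ we have $I^{(hq-j)}I^j\subset I^{[q]}$. So if $u\in I^{(hq-j)}$, then
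$$
z^{kj}u\in(z^q,t^{aq})S.
$$
As long as $kj<q$, we can cancel $z^{kj}$ and conclude that $v(u)\ge aq$. Thus about $q/k$ of the $hq$ orders of vanishing were not needed.

For an arbitrary regular ring, one step resembles an argument of Cutkosky \cite{C}. To prove McAdam's theorem for divisorial filtrations without resolution of singularities, he passes to a finite extension and uses the fact that the Rees algebra of the extended filtration is integral over the original Rees algebra. We work with the extension obtained by adjoining an $n$-th root. Integrality gives a system of parameters in the extended Rees algebra, and a single relation on these parameters replaces the Frobenius map (Proposition \ref{Root}).

Proposition \ref{Root} is a case of the Brian\c con-Skoda theorem for big Cohen-Macaulay algebras (see Heitmann and Ma \cite{HM}, and Rodr\'iguez-Villalobos and Schwede \cite{RS}, whose proof also uses Rees algebras and functoriality). Adjoining roots to prove Theorem \ref{Uniform} with such algebras is the method of Murayama \cite{Mu}. The new ingredients here are the surface $S$ and the cancellation of $z^{kj}$.

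\section{Valuations, Rees algebras and roots}

Regular rings and local rings are Noetherian. The maximal ideal of a local ring $A$ is denoted by $m_A$. If $W$ is any multiplicative set in $R$, we write
$$
I_W^{(n)}=I^nR_W\cap R.
$$

\subsection{Rees valuations}\label{SecRees}

Let $J$ be a nonzero proper ideal in a regular domain $R$. The Rees valuations $v_1,\ldots,v_r$ of $J$ are discrete valuations of the quotient field of $R$, which we normalize to have value group $\ZZ$. They are nonnegative on $R$, satisfy $v_i(J)>0$, and
\begin{equation}\label{eqRees}
\overline{J^n}=\{u\in R\mid v_i(u)\ge nv_i(J)\mbox{ for }1\le i\le r\}
\end{equation}
for all $n$ (\cite[Theorem 10.2.2]{HS}). Since the local rings of $R$ are analytically unramified, their valuation rings are essentially of finite type over $R$ (\cite[Theorem 9.2.2]{HS}).

We will use the Brian\c con-Skoda theorem of Lipman and Sathaye \cite{LS}. Let $R$ be regular, and let $\mu\ge 1$. If $J$ is generated by $\mu$ elements, or if $\dim R\le\mu$, then
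\begin{equation}\label{eqBS}
\overline{J^{n+\mu-1}}\subset J^n\mbox{ for all }n\ge1.
\end{equation}

\subsection{Absolute integral closures}

Let $A$ be a complete local domain whose residue field has characteristic $p>0$. Let $A^+$ be the integral closure of $A$ in an algebraic closure of its quotient field, and let $B(A)$ be the $m_A$-adic completion of $A^+$.

\begin{Theorem}\label{BCM}(Hochster and Huneke \cite{HH1}, Bhatt \cite{B})
Every system of parameters of $A$ is a regular sequence on $B(A)$. In particular, $m_AB(A)\ne B(A)$.
\end{Theorem}

Indeed, some system of parameters is a regular sequence on $A^+$, by \cite{HH1} in characteristic $p$ and by \cite{B} in mixed characteristic. The statement for the completion then follows from \cite[Corollary 8.5.3]{BH}. We will use the following standard properties.
\begin{enumerate}
\item[(B1)] If $A\subset A'\subset A^+$ and $A'$ is finite over $A$, then $B(A')=B(A)$.
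\item[(B2)] A local homomorphism $A\rightarrow A'$ of such domains extends to a homomorphism $A^+\rightarrow (A')^+$, and so to a homomorphism $B(A)\rightarrow B(A')$.
\item[(B3)] If $A$ is regular, then $B(A)$ is flat over $A$ (\cite[6.7]{HH1}).
\end{enumerate}

\subsection{The Rees algebra of a root}

\begin{Proposition}\label{Root}
Let $R$ be a complete regular local ring of residue characteristic $p>0$, and $x_1,\ldots,x_h\in m_R$. Let $s,n$ be positive integers and $d=h+s-1$. Suppose that $w\in R^+$ and $w^n\in(x_1,\ldots,x_h)^{nd}R$. Then
$$
w\in(x_1,\ldots,x_h)^sB(R).
$$
\end{Proposition}

\begin{proof}
We may assume that $w\ne0$. Write $w^n=F(x_1,\ldots,x_h)$, where $F$ is a form of degree $nd$ with coefficients in $R$. Let $Q=R[[X_1,\ldots,X_h]]$, and choose $\omega\in Q^+$ with $\omega^n=F(X)$. By (B2), the substitution $X_i\mapsto x_i$ extends to a homomorphism $B(Q)\rightarrow B(R)$. It takes $\omega$ to the product of $w$ and a root of unity. So it suffices to show that $\omega\in(X_1,\ldots,X_h)^sB(Q)$.

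We have that
$$(X_1,\ldots,X_h)^s=\bigcap\,(X_1^{a_1},\ldots,X_h^{a_h}),
$$
where the intersection is over the positive integers $a_i$ with $a_1+\cdots+a_h=d$. This finite intersection commutes with extension to $B(Q)$ by (B3). We may therefore fix such $a_i$, and show that
\begin{equation}\label{eqOmega}
\omega\in(X_1^{a_1},\ldots,X_h^{a_h})B(Q).
\end{equation}

Let $A=Q[\omega]$, a complete local domain which is finite over $Q$. Let $\tau$ be an indeterminate, and define
$$
T=A[X_1\tau,\ldots,X_h\tau,\ \omega\tau,\omega\tau^2,\ldots,\omega\tau^d]\subset A[\tau].
$$
For $0\le j\le d$, the element $(\omega\tau^j)^n=F(X)\tau^{jn}$ lies in the graded maximal ideal $\mathfrak M$ of the Rees algebra $Q[X_1\tau,\ldots,X_h\tau]$. Thus $T$ is finite over this Rees algebra, there is a unique prime $M$ of $T$ over $\mathfrak M$, and
$$
\dim T_M={\rm ht}\,\mathfrak M=\dim R+h+1.
$$
Define elements of $M$ by
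$$
y_1=X_1^{a_1},\quad y_i=X_i^{a_i}-(X_{i-1}\tau)^{a_{i-1}}\ \ (2\le i\le h),\quad y_{h+1}=(X_h\tau)^{a_h}.
$$

We claim that they are part of a system of parameters of $T_M$. Let $\mathfrak q$ be a prime containing them. Then $X_1\in\mathfrak q$. Suppose that $X_i\in\mathfrak q$ for some $i<h$. Since $X_i(X_{i+1}\tau)=X_{i+1}(X_i\tau)$, one of $X_{i+1}$ and $X_i\tau$ lies in $\mathfrak q$. Since $y_{i+1}\in\mathfrak q$, both do. Finally, $X_h\tau\in\mathfrak q$ since $y_{h+1}\in\mathfrak q$. So $\mathfrak q$ contains all the $X_i$ and $X_i\tau$. It follows that $y_1,\ldots,y_{h+1}$ and a system of parameters of $R$ generate an ideal with radical $M$, which proves the claim.

Let $b_i=a_i+\cdots+a_h$, so that $b_i\le d$. The sum $\sum_{i=1}^hy_i\tau^{b_i}$ telescopes to $y_{h+1}$. Multiplying by $\omega$, we obtain the relation
\begin{equation}\label{eqRel}
\omega y_{h+1}=\sum_{i=1}^h(\omega\tau^{b_i})y_i\in(y_1,\ldots,y_h)T.
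\end{equation}

Setting $\tau=0$ gives a surjection from the completion $\widehat{T_M}$ to $A$. Let $T'$ be the quotient of $\widehat{T_M}$ by a minimal prime contained in the kernel. Since $T_M$ is an excellent domain, $\widehat{T_M}$ is equidimensional. So $y_1,\ldots,y_{h+1}$ are part of a system of parameters of $T'$. By (\ref{eqRel}) and Theorem \ref{BCM},
$$
\omega\in(y_1,\ldots,y_h)B(T').
$$
The homomorphism $B(T')\rightarrow B(A)=B(Q)$ fixes $\omega$ and takes $y_i$ to $X_i^{a_i}$ for $i\le h$. This proves (\ref{eqOmega}).
\end{proof}

\section{A cancellation theorem}

In this section we prove the form of the cancellation argument of the introduction which is valid in all characteristics.

\begin{Proposition}\label{Cancel}
Let $\phi:R\rightarrow S$ be a local homomorphism of regular local rings, and let $z,t$ be part of a regular system of parameters of $S$. Let $h,s,n,a$ be positive integers, and $b,e$ be nonnegative integers with $e<n$. Suppose that an ideal $J$ and elements $x_1,\ldots,x_h,c,U$ of $R$ satisfy the following conditions.
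\begin{enumerate}
\item[a)] $(x_1,\ldots,x_h)^s\subset J$, and $c$ is a nonzero divisor on $R/J$.
\item[b)] $cU\in(x_1,\ldots,x_h)^{n(h+s-1)}$.
\item[c)] $JS\subset(z,t^a)$.
\item[d)] $\phi(U)=z^e(\varepsilon t^b+zg)$, where $\varepsilon,g\in S$ and $\varepsilon$ is a unit.
\end{enumerate}
Then $b\ge an$.
\end{Proposition}

\begin{proof}
\noindent{\bf Step 1.} Suppose that the residue characteristic is $p>0$. The assumptions are preserved by completion, so we may assume that $R$ and $S$ are complete. By a) and c), the $x_i$ lie in $m_R$.

Choose $w\in R^+$ with $w^n=U$. By b) and Proposition \ref{Root},
$$
cw\in(x_1,\ldots,x_h)^sB(R)\subset JB(R).
$$
By a) and (B3), $c$ is a nonzero divisor on $B(R)/JB(R)$. Thus $w\in JB(R)$.

Extend $\phi$ as in (B2), and let $B=B(S)$. Choose $\zeta\in S^+$ with $\zeta^n=z$. By d), we have that $\phi(w)=\zeta^ew_1$, where $w_1\in S^+$ and $w_1^n=\varepsilon t^b+zg$. By c),
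$$
\zeta^ew_1\in(\zeta^n,t^a)B.
$$
The elements $\zeta,t$ are part of a system of parameters of $S[\zeta]$. By (B1) and Theorem \ref{BCM}, they form a regular sequence on $B$ in either order. Since $e<n$, we obtain
$$
w_1\in(\zeta^{n-e},t^a)B\subset(\zeta,t^a)B.
$$
Taking $n$-th powers gives $t^b\in(\zeta,t^{an})B$. If $b<an$, we can cancel $t^b$ modulo $\zeta$ to get $1\in(\zeta,t)B$, a contradiction.

\noindent{\bf Step 2.} Suppose that the residue characteristic is zero. We may assume that $S$ is complete, so that it is a power series ring over a field of characteristic zero, with $z,t$ among the variables. Then the homomorphisms $\ZZ\rightarrow R$ and $\ZZ[z,t]\rightarrow S$ are regular. By Popescu's theorem \cite{P}, $R$ is a filtered colimit of smooth $\ZZ$-algebras, and $S$ is a filtered colimit of smooth $\ZZ[z,t]$-algebras.

Choose a smooth $\ZZ$-algebra $R_0\rightarrow R$ containing lifts of $x_1,\ldots,x_h,c,U$ which satisfy b). Let
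$$
J_0=(x_1,\ldots,x_h)^sR_0:c^\infty.
$$
Then a) holds for $J_0$ in $R_0$. The image of $J_0$ in $R$ lies in $J$, by a) for $J$. Hence $J_0S\subset(z,t^a)$.

Now $R_0$ is finitely presented and $J_0$ is finitely generated. So $R_0\rightarrow S$ factors through a smooth $\ZZ[z,t]$-algebra $S_0\rightarrow S$ in which c) holds for $J_0$, and d) holds with $\varepsilon$ a unit. The ideal $(z,t)S_0$ is proper, since its extension to $S$ is. Let $\mathfrak n$ be a maximal ideal containing it. Then $(S_0)_{\mathfrak n}$ is a regular local ring with finite residue field, and $z,t$ are part of a regular system of parameters. The conclusion follows from Step 1, applied to $(R_0)_{\mathfrak n\cap R_0}\rightarrow(S_0)_{\mathfrak n}$.
\end{proof}

\section{The stable Harbourne conjecture}\label{SecProof}

\subsection{Surfaces through a valuation}

In this subsection, $R$ is a regular domain and $I$ is a nonzero ideal. We fix a discrete valuation $v$ of the quotient field of $R$, with value group $\ZZ$, whose valuation ring $V$ contains $R$.

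\begin{Definition}\label{DefSurf}
A surface of exponent $k\ge1$ for $(I,v)$ consists of
\begin{enumerate}
\item[1)] a flat homomorphism $R\rightarrow R'$ to a regular local ring;
\item[2)] a local homomorphism $R'\rightarrow S$ to a two dimensional regular local ring with regular parameters $z,t$, such that $S/zS\cong V$ as $R$-algebras;
\item[3)] an element $f\in IR'$ whose image in $S$ is $z^k$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{Surface}
Suppose that $I$ has height at least two, $v(I)>0$, and $V$ is essentially of finite type over $R$. Then $(I,v)$ has a surface of some exponent.
\end{Lemma}

\begin{proof}
There is a surjection $R'\rightarrow V$, where $R'$ is the localization of a polynomial ring over $R$ at a prime ideal. By flatness, the proper ideal $IR'$ has height at least two. Let $S$ be a regular quotient of $R'$ of smallest possible dimension such that $R'\rightarrow V$ factors through $S$ and
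$$
\dim S/IS\le\dim S-2.
$$
Let $\mathfrak y$ be the kernel of $S\rightarrow V$. Since $V$ is regular of dimension one, $\mathfrak y$ is generated by $\dim S-1$ members of a regular system of parameters.

Suppose that $\dim S\ge3$. As $IV\ne0$, the only prime containing both $\mathfrak y$ and $IS$ is $m_S$. By prime avoidance, there exists $y\in\mathfrak y\setminus m_S^2$ which lies in no minimal prime of $IS$ other than $m_S$. Then $S/yS$ is regular, and
$$
\dim S/(IS+yS)\le\max\{\dim S/IS-1,0\}\le\dim S/yS-2.
$$
This contradicts the choice of $S$.

Thus $\dim S=2$, $\mathfrak y=zS$ for a regular parameter $z$, and $IS$ is $m_S$-primary. So $z^k\in IS$ for some $k\ge 1$, and $z^k$ lifts to an element $f\in IR'$.
\end{proof}

\begin{Proposition}\label{Ineq}
Let $W$ be a multiplicative set in $R\setminus\{0\}$ such that $IR_W$ has a reduction generated by $h\ge2$ elements. Let $J=I_W^{(s)}$. Suppose that $v(J)>0$, and that $(I,v)$ has a surface of exponent $k$. Then
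$$
v(u)\ge\frac{m\,v(J)}{h+s-1-\frac1k}
$$
for all $m\ge1$ and $u\in I_W^{(m)}$.
\end{Proposition}

\begin{proof}
Let $d=h+s-1$ and $a=v(J)$. We may assume that $u\ne0$. Choose $x_1,\ldots,x_h\in I$ which generate a reduction of $IR_W$. Then there exists $r\ge 0$ such that
\begin{equation}\label{eqRed}
I^lR_W\subset(x_1,\ldots,x_h)^{l-r}R_W\mbox{ for all }l\ge r.
\end{equation}
For a positive integer $n$, let
$$
j=\left\lfloor\frac{n-1}{k}\right\rfloor,\qquad i=\left\lceil\frac{nd+r-j}{m}\right\rceil,\qquad U=u^if^j\in R'.
$$
We verify the assumptions of Proposition \ref{Cancel} for $R'\rightarrow S$ and the ideal $JR'$.

Since $im+j-r\ge nd$, it follows from (\ref{eqRed}) that there exists $c\in W$ with
$$
cu^iI^j\subset(x_1,\ldots,x_h)^{nd}.
$$
This gives b). The element $c$ is a nonzero divisor on $R/J$ by the definition of $J$, and hence on $R'/JR'$ by flatness. Since $(x_1,\ldots,x_h)^s\subset I^s\subset J$, we have a). The image of $t$ is a uniformizing parameter of $V$, so $JS\subset(z,t^a)$, which is c). Finally, the image of $U$ in $S$ is $z^{kj}u^i$. So d) holds with $e=kj<n$ and $b=i\,v(u)$.

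Proposition \ref{Cancel} now gives $i\,v(u)\ge an$. As $n\rightarrow\infty$, the ratio $i/n$ tends to $(d-\frac1k)/m$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}\label{SecMain}

Let $d=h+s-1$.

\noindent{\bf Step 1.} Suppose that $R$ is a domain and $I$ has height at least two. Let $W$ be any multiplicative set in $R\setminus\{0\}$ such that $IR_W$ has a reduction generated by $h$ elements, and let $J=I_W^{(s)}$. We show that there exists $k$ such that
\begin{equation}\label{eqStep1}
I_W^{(m)}\subset\overline{J^n}\mbox{ whenever }m\ge\left(d-\tfrac1k\right)n.
\end{equation}
This is clear if $J=R$. Otherwise, let $v_1,\ldots,v_r$ be the Rees valuations of $J$. Since $I^s\subset J$, we have that $v_i(I)>0$. By Lemma \ref{Surface}, $(I,v_i)$ has a surface of some exponent $k_i$. Let $k$ be any integer with $k\ge k_i$ for all $i$. If $u\in I_W^{(m)}$ and $m\ge(d-\frac1k)n$, then $v_i(u)\ge nv_i(J)$ for all $i$ by Proposition \ref{Ineq}. So (\ref{eqStep1}) follows from (\ref{eqRees}).

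\noindent{\bf Step 2.} Suppose that $R$ is a domain and $I$ is a nonzero proper ideal. Let $W$ be the complement of the union of the associated primes of $R/I$, and assume that $IR_W$ has a reduction generated by $h$ elements.

Since $R$ is locally factorial, we can write $I=\mathfrak gI'$, where $\mathfrak g$ is an invertible ideal and $I'$ is either $R$ or an ideal of height at least two. The associated primes of $R/\mathfrak g^m$ are the height one minimal primes of $I$, so they do not meet $W$. Hence
$$
I^{(m)}=\mathfrak g^m(I')_W^{(m)}\mbox{ for all }m.
$$
As $R_W$ is semilocal, $\mathfrak gR_W$ is principal. So $I'R_W$ also has a reduction generated by $h$ elements. Let $k$ be given by Step 1 for $I'$, taking $k=1$ if $I'=R$.

Suppose that $m\ge(d-\frac1k)n$. Then $m\ge sn$, since $h\ge2$. Thus
$$
I^{(m)}\subset\mathfrak g^{sn}\,\overline{\left((I')_W^{(s)}\right)^n}\subset\overline{(I^{(s)})^n}.
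$$

\noindent{\bf Step 3.} Now let $R$ and $I$ be arbitrary. A regular ring is a finite product of regular domains, and the theorem is trivial for the zero and unit ideals. So we may assume that $R$ is a domain and $I$ is nonzero and proper.

Passing to a polynomial ring $R[Y]$ replaces the associated primes $P$ of $R/I$ with the primes $PR[Y]$. It commutes with symbolic powers and preserves the analytic spreads $\ell(IR_P)$. Further, $\overline{\mathfrak aR[Y]}\cap R=\overline{\mathfrak a}$ for every ideal $\mathfrak a$ of $R$. So we may assume that the residue fields of the associated primes are infinite.

Then $IR_P$ has a reduction generated by $h$ elements for each maximal ideal $P$ of the semilocal ring $R_W$. Whether $h$ elements generate a reduction of $IR_P$ depends only on their classes in $IR_P/PIR_P$. By the Chinese remainder theorem, the same $h$ elements of $IR_W$ can be used for all $P$. They generate a reduction of $IR_W$, and the theorem follows from Step 2. \qed

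\subsection{Proof of Theorem \ref{Stable}}\label{SecStable}

Let $d=h+s-1$ and $J=I^{(s)}$. Let $k$ be as in Theorem \ref{Main}, and $\mu$ be as in (\ref{eqBS}). Then
\begin{equation}\label{eqLin}
I^{(m)}\subset J^n\mbox{ whenever }m\ge\left(d-\tfrac1k\right)(n+\mu-1).
\end{equation}
This inequality holds for $m=dn-C$ as soon as
\begin{equation}\label{eqN0}
n\ge k\left(C+d(\mu-1)\right),
\end{equation}
which proves 1).

For 2), take $s=1$, so that $J=I$ and $d=h$. Let $n_1=k(h(\mu-1)+1)$, and suppose that $I^{(m)}\not\subset I^n$. If $n\le n_1$, then $m\le hn-1$ by Theorem \ref{Uniform}, so $\frac mn\le h-\frac1{n_1}$. If $n>n_1$, then by (\ref{eqLin}),
$$
\frac mn<h-\frac1k+\frac{h(\mu-1)}{n_1}=h-\frac1{n_1}.
$$
Thus
\begin{equation}\label{eqRho}
\rho(I)\le h-\frac{1}{k(h(\mu-1)+1)}<h.
\end{equation}
\qed

\section{The exponent in a polynomial ring}\label{SecEff}

In this section we prove Theorem \ref{Effective}. The surface will be a line through the $V$-valued point defined by the valuation. The element $f$ will be the equation of a cone which contains $V(I)$ and has its vertex at this point.

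\begin{Lemma}\label{Cone}
Let $K$ be a perfect field, and let $I$ be a proper radical ideal of height at least two in $R=K[x_1,\ldots,x_N]$. Define $\delta$ as in Theorem \ref{Effective}. Let $v$ be a Rees valuation of a nonzero proper ideal of $R$. Then $(I,v)$ has a surface of exponent at most $\delta$.
\end{Lemma}

\begin{proof}
Let $V$ be the valuation ring of $v$, $t$ be a uniformizing parameter, and $L$ be the quotient field of $V$. Since $V$ is the localization of a finitely generated $K$-domain of dimension $N\ge2$ at a height one prime, its residue field is infinite.

Regard $A=V\otimes_KR$ as a flat $R$-algebra through the second factor. Then $A=V[Y_1,\ldots,Y_N]$, where $Y_i=1\otimes x_i-x_i\otimes1$. The quotient $A/(Y_1,\ldots,Y_N)$ is $V$, with its given $R$-algebra structure.

Let $\overline L$ be an algebraic closure of $L$, and let $X$ be the subscheme of affine space defined by $I\overline L[Y]$. It is reduced since $K$ is perfect. Its components have dimension at most $N-2$, and their degrees add up to $\delta$. The origin $Y=0$ does not lie on $X$, since $I\ne0$.

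Let $Z$ be the projective closure of a component of $X$. Projection from the origin maps $Z$ finitely onto a proper subvariety of $\PP^{N-1}$ of degree at most $\deg Z$. This subvariety lies on a hypersurface of degree at most $\deg Z$. Multiplying the equations of these hypersurfaces, we obtain a nonzero form in $Y_1,\ldots,Y_N$ of some degree $k$, with $1\le k\le\delta$, which belongs to $I\overline L[Y]$. The space of forms of degree $k$ in this ideal is defined over $L$. So there is a nonzero form $G\in IL[Y]$ of degree $k$.

Scale $G$ so that its coefficients lie in $V$ and one of them is a unit. The $V$-module $A/IA=V\otimes_KR/I$ is torsion free, so $G\in IA$. Since the residue field of $V$ is infinite, there exists $\alpha\in V^N$ such that $G(\alpha)$ is a unit. Let $S=V[z]_{(z,t)}$, and define a $V$-algebra homomorphism $A\rightarrow S$ by $Y_i\mapsto\alpha_iz$. Let $R'$ be the localization of $A$ at the preimage of $m_S$. Then $f=G(\alpha)^{-1}G$ lies in $IR'$ and maps to $z^k$, as required.
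\end{proof}

\begin{proof}[Proof of Theorem \ref{Effective}]
Since $I$ is radical of big height $h$, the ideal $IR_W$ is generated by $h$ elements. So Step 2 of Subsection \ref{SecMain} applies directly. There $I'$ is the intersection of the minimal primes of $I$ of height at least two, and the sum of the degrees of its components is at most $\delta$. By Lemma \ref{Cone}, all the exponents $k_i$ in Step 1 can be taken to be at most $\delta$. Thus Theorem \ref{Main} holds with $k=\delta$.

The remaining statements follow from (\ref{eqN0}) and (\ref{eqRho}), taking $s=1$, $C=h-1$ and $\mu=N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} B. Bhatt, Cohen-Macaulayness of absolute integral closures, arXiv:2008.08070.

\bibitem{BGHN} S. Bisui, E. Grifo, H. T. H\`a and T. T. Nguyen, Chudnovsky's conjecture and the stable Harbourne-Huneke containment, Trans. Amer. Math. Soc. Ser. B 9 (2022).

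\bibitem{BoH} C. Bocci and B. Harbourne, Comparing powers and symbolic powers of ideals, J. Algebraic Geom. 19 (2010).

\bibitem{BH} W. Bruns and J. Herzog, Cohen-Macaulay rings, revised edition, Cambridge University Press, 1998.

\bibitem{C} S. D. Cutkosky, The Rees algebra and analytic spread of a divisorial filtration, arXiv preprint, July 2024.

\bibitem{DD} M. DiPasquale and B. Drabkin, On resurgence via asymptotic resurgence, J. Algebra 587 (2021).

\bibitem{DFMS} M. DiPasquale, C. Francisco, J. Mermin and J. Schweig, Asymptotic resurgence via integral closures, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{DST} M. Dumnicki, T. Szemberg and H. Tutaj-Gasi\'nska, Counterexamples to the $I^{(3)}\subset I^2$ containment, J. Algebra 393 (2013).

\bibitem{ELS} L. Ein, R. Lazarsfeld and K. Smith, Uniform bounds and symbolic powers on smooth varieties, Invent. Math. 144 (2001).

\bibitem{G} E. Grifo, A stable version of Harbourne's conjecture and the containment problem for space monomial curves, J. Pure Appl. Algebra 224 (2020).

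\bibitem{GH} E. Grifo and C. Huneke, Symbolic powers of ideals defining $F$-pure and strongly $F$-regular rings, Int. Math. Res. Not. (2019).

\bibitem{GHM1} E. Grifo, C. Huneke and V. Mukundan, Expected resurgences and symbolic powers of ideals, J. London Math. Soc. 102 (2020).

\bibitem{GHM2} E. Grifo, C. Huneke and V. Mukundan, Expected resurgence of ideals defining Gorenstein rings, Michigan Math. J. 73 (2023).

\bibitem{HM} R. Heitmann and L. Ma, Extended plus closure in complete local rings, J. Algebra 571 (2021).

\bibitem{HH1} M. Hochster and C. Huneke, Infinite integral extensions and big Cohen-Macaulay algebras, Ann. of Math. 135 (1992).

\bibitem{HH2} M. Hochster and C. Huneke, Comparison of symbolic and ordinary powers of ideals, Invent. Math. 147 (2002).

\bibitem{HS} C. Huneke and I. Swanson, Integral closure of ideals, rings, and modules, Cambridge University Press, 2006.

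\bibitem{LS} J. Lipman and A. Sathaye, Jacobian ideals and a theorem of Brian\c con-Skoda, Michigan Math. J. 28 (1981).

\bibitem{MS} L. Ma and K. Schwede, Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers, Invent. Math. 214 (2018).

\bibitem{Mu} T. Murayama, Uniform bounds on symbolic powers in regular rings via closure theory, arXiv:2205.01153.

\bibitem{P} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. 104 (1986).

\bibitem{RS} S. Rodr\'iguez-Villalobos and K. Schwede, The Brian\c con-Skoda theorem via weak functoriality of big Cohen-Macaulay algebras, arXiv:2406.02433.

\end{thebibliography}

\end{document}
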